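\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\def\bbZ{{\mathbb Z}}
\def\e{{\cal E}}
\def\calp{{\cal P}}
\def\calq{{\cal Q}}
\def\calx{{\cal X}}
\def\calz{{\cal Z}}
\DeclareMathOperator{\disc}{disc}
\DeclareMathOperator{\dens}{dens}
\DeclareMathOperator{\irr}{irr}
\DeclareMathOperator{\hol}{hol}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\dist}{dist}
\newcommand{\stm}[1]{\par\medskip\noindent{\bf #1}.}
\newcommand{\pf}[1]{\par\medskip{\bf #1}.}
\newcommand{\eop}{\hfill$\dashv$\par\medskip}

\begin{document}
\title{\textbf{Groups Whose Ergodic Actions Are Mixing of All Orders}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

Let an infinite countable group $\Gamma$ act in a measure preserving way on a standard probability space $(X,\mu)$, atoms being allowed, and write $(\gamma\cdot f)(x)=f(\gamma^{-1}\cdot x)$. Bounded functions $f_1,\dots,f_k$ on $X$ have the {\it correlation function}
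\[
C(t)=\int\prod_{i=1}^k t_i\cdot f_i\,d\mu,\qquad t=(t_1,\dots,t_k)\in\Gamma^k .
\]
A sequence in $\Gamma^k$ is {\it divergent} if $t_i^{-1}t_j\to\infty$ along it, for all $i\neq j$. The action is {\it $k$-mixing} if $C(t)\to\prod_i\int f_i$ along every divergent sequence, for all $f_1,\dots,f_k$. Thus 2-mixing is ordinary mixing. The action is {\it mixing of all orders} if it is $k$-mixing for every $k$.

For a connected, non-compact simple Lie group with finite center, Howe and Moore \cite{HM} proved that every ergodic action is mixing, and Mozes \cite{M} proved that every ergodic action is mixing of all orders. These theorems are different in kind. The first concerns positive-definite functions, and it has been extended to other non-discrete groups (see Caprace-Thom \cite{CT} for recent examples). Higher correlations are not determined by the unitary representation on $L^2(X,\mu)$: Ledrappier's action of $\bbZ^2$ \cite{L} has the spectrum of a Bernoulli shift but is not 3-mixing. Mozes' proof depends on the Lie structure.

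Schmidt \cite{S} asked whether ergodicity can imply mixing for an infinite {\it discrete} group. Ioana-Kechris-Tsankov \cite[Section 3, (C)]{IKT} suggested co-induction as a way of showing that it cannot. Such a group must be finitely generated, and all its proper subgroups must be finite \cite[Section 3]{CCLTV}, so the arguments used for Lie groups have no counterpart in it. We show that nevertheless the full theorem of Mozes holds for some discrete groups.

\stm{Theorem 1} {\it There is an infinite, finitely generated group $\Gamma$ such that every ergodic, measure preserving action of $\Gamma$ is mixing of all orders. In fact every non-elementary, torsion-free hyperbolic group has such a quotient.}
\medskip

The main point is an estimate for all correlation functions which does not depend on the action. Let $\lambda$ be the left regular representation. For a finitely supported probability measure $\nu$ on $\Gamma^k$ put
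\[
\rho(\nu)=\max_{i\neq j}\Big\Vert\sum_t\nu(t)\,\lambda(t_i^{-1}t_j)\Big\Vert .
\]
This number involves only the two-point marginals of $\nu$.

\stm{Theorem 2} {\it There are absolute constants $A,c>0$ such that the groups in Theorem 1 can be chosen with the following property. For every $k\geq2$, every finitely supported probability measure $\nu$ on $\Gamma^k$, every ergodic action of $\Gamma$ and all measurable $f_1,\dots,f_k:X\to[0,1]$,
\[
\sum_t\nu(t)\,\Big|C(t)-\prod_{i=1}^k\int f_i\,d\mu\Big|\leq A\,k\,\rho(\nu)^c .
\]}

For Lie groups, quantitative multiple mixing of smooth functions is due to Bj\"orklund-Einsiedler-Gorodnik \cite{BEG}. Note that the groups above have many actions. They are non-amenable, so their free ergodic actions cannot be classified by countable structures, even up to orbit equivalence \cite[Theorem 5]{IKT}.

Schmidt and Ward \cite{SW} related multiple mixing of algebraic $\bbZ^d$-actions to the finiteness theorem for $S$-unit equations. That theorem fails in positive characteristic, which is the source of Ledrappier's example. For our groups it holds in every module without fixed vectors.

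\stm{Theorem 3} {\it Let $\Gamma$ be as in Theorem 1, let $M$ be a $\bbZ\Gamma$-module with no non-0 fixed element, and let $m_0,\dots,m_k\in M$. Then the equation
\[
\gamma_1m_1+\dots+\gamma_km_k=m_0
\]
has only finitely many solutions $(\gamma_1,\dots,\gamma_k)\in\Gamma^k$ in which no non-empty subsum of the left-hand side vanishes.}
\medskip

The method is combinatorial. In a sufficiently dense random $k$-uniform hypergraph with random signs, no function on the vertices can distinguish the positive hyperedges from the negative ones. Suppose such a hypergraph can be mapped to $\Gamma$ so that the positive hyperedges go to translates of tuples from one list, and the negative ones to translates of tuples from another. Then no correlation function can separate the two lists. We impose relations which produce these maps.

In Section 1 we state the resulting group theoretic theorem, and in Section 2 we derive Theorems 1--3 from it. Ordinary mixing is obtained there as an intermediate step. Section 3 studies random hypergraphs labelled by a hyperbolic group, Section 4 gives estimates which are uniform over Dehn fillings, and Section 5 constructs the group.

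\medskip
{\bf Remark.} Several ideas come from earlier work. Torsion groups obtained as limits of hyperbolic groups are due to Gromov and Ol'shanskii \cite{O}. The use of randomly labelled graphs as relators, with cancellation controlled by a spectral radius, is Gromov's \cite{G}; see also Arzhantseva-Delzant \cite{AD}. Osin and Sonkin \cite{OS} used a limit construction to obtain Kazhdan constants that are uniform over generating sets. The additional ingredients here are signed hypergraphs as relators, and a way of imposing them in three successive steps so that the relations still to be imposed are not obstructed.

\medskip
{\bf Remark.} The groups we obtain are not finitely presented, and the constant $c$ is very small. We do not know whether every discrete group whose ergodic actions are all mixing satisfies the conclusion of Theorem 1.

\section{Correlations and signed hypergraphs}

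{\bf (A)} Let $G$ be a group and $k\geq2$. A {\it $k$-diagram} $\Theta$ over $G$ consists of a finite set of {\it vertices} $V=V_1\sqcup\dots\sqcup V_k$, a finite non-empty set of {\it cells} $\e$, and, for each cell $e$,
\[
\text{vertices }v_i(e)\in V_i\ (1\leq i\leq k),\quad\text{a {\it label} }t(e)\in G^k,\quad\text{a {\it sign} }s(e)=\pm1 .
\]
Different cells may carry the same data. A diagram over $G$ is also a diagram over any quotient of $G$. Its {\it discrepancy} is
\[
\disc(\Theta)=\max_{F:V\to[0,1]}\Big|\frac1{|\e|}\sum_{e\in\e}s(e)\prod_{i=1}^kF(v_i(e))\Big| .
\]
The sum is affine in each value of $F$, so the maximum is attained at a $\{0,1\}$-valued function.

We say that $\Theta$ {\it closes up} in $G$ if there is a map $\phi:V\sqcup\e\to G$ with $\phi(v_i(e))=\phi(e)t_i(e)$ for all $e,i$. A {\it lift} of $\Theta$ is a $k$-diagram $\Theta'$ together with maps $V_i'\to V_i$ and $\e'\to\e$ which commute with the $v_i$ and preserve labels and signs.

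\medskip
{\bf (B)} Fix an infinite, torsion-free hyperbolic group $G_0$ with property (T). Every non-elementary, torsion-free hyperbolic group has such a quotient: by Ol'shanskii \cite{O} it has a common non-elementary, torsion-free hyperbolic quotient with a torsion-free cocompact lattice in ${\rm Sp}(2,1)$. Put
\[
L=6\cdot5000^2\cdot2002 .
\]

A {\it task} is a pair $(\Theta,q)$, where $\Theta$ is a $k$-diagram over $G_0$ in which each $V_i$ is a single point and exactly half of the cells are positive, and $q\geq100k$ is an integer. So $\Theta$ amounts to two lists of $k$-tuples of equal length, and $\disc(\Theta)=0$. Let $G$ be a quotient of $G_0$. The task is {\it ripe} in $G$ if $\rho(\nu)\leq q^{-L}$, where $\nu$ is the distribution in $G^k$ of the label of a uniformly chosen cell. It is {\it solved} in $G$ if $\Theta$ has a lift of discrepancy $\leq60/q$ which closes up in $G$. Both notions depend only on the images of the labels in $G$, so we may also specify tasks by labels in $G$.

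For finitely supported $f\geq0$ on $G$ we have $\Vert\lambda(f)\Vert=\lim_n\big((f^**f)^{*n}(1)\big)^{1/2n}$. So this norm is monotone in $f$, and it does not decrease when $f$ is pushed forward to a quotient. In particular, a task which is ripe in a quotient of $G$ is ripe in $G$. A task which is solved in $G$ is solved in all quotients of $G$.

\stm{Lemma 1.1} {\it Let the task $(\Theta,q)$ be solved in $\Gamma$. For any measure preserving action of $\Gamma$ and any $f_1,\dots,f_k:X\to[0,1]$,
\[
\min_{s(e)=1}C(t(e))-\max_{s(e)=-1}C(t(e))\leq240/q .
\]}
\pf{Proof} Call the minimum $\beta$ and the maximum $\alpha$. Let $\Theta'$ be a lift of discrepancy $\leq60/q$ which closes up via $\phi$. For $x\in X$ and $v\in V_i'$ put $F_x(v)=(\phi(v)\cdot f_i)(x)$. Since $\mu$ is invariant, $\int\prod_iF_x(v_i(e))\,d\mu(x)=C(t(e))$. So the average of $s(e)C(t(e))$ over the cells of $\Theta'$ has absolute value $\leq60/q$. Taking $F=1$, the same holds for the average of $s(e)$. Thus the average of
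\[
s(e)\Big(C(t(e))-\frac{\alpha+\beta}2\Big)
\]
is at most $120/q$, while each of these numbers is at least $(\beta-\alpha)/2$.\eop

We need one special family of tasks. A {\it pattern} $\tau$ consists of an integer $q\geq200$, an even integer $D\geq4q^{2L}$, and elements $a_1,\dots,a_D,b_1,\dots,b_D$ of $G_0$. For a group element $g$, let $\tau(g)$ be the task with parameter $q$, with $k=2$, and with cells $e=1,\dots,D$, where
\[
t(e)=(1,a_egb_e),\qquad s(e)=1\Leftrightarrow e\leq D/2 .
\]
The pattern is {\it faithful} in a quotient $G$ if the $a_e$ are distinct in $G$ and the $b_e$ are distinct in $G$.

\stm{Theorem 1.2} {\it The group $G_0$ has an infinite torsion quotient $\Gamma$ such that:

(i) Every task which is ripe in $\Gamma$ is solved in $\Gamma$.

(ii) If the pattern $\tau$ is faithful in $\Gamma$, then $\tau(g)$ is solved in $\Gamma$ for all but finitely many $g\in\Gamma$.}
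\medskip

The proof is given in Section 5.

\section{Mixing of all orders}

In this section $\Gamma$ is a group as in 1.2. It is infinite and has property (T), so it is not amenable. Fix a finitely supported, symmetric probability measure on $\Gamma$ whose support contains 1 and generates $\Gamma$, and let $\omega_n$ be its $n$th convolution power. By Kesten's theorem, $\Vert\lambda(\omega_n)\Vert\to0$. By the spectral theorem, $\omega_n\cdot f\to\int f$ in $L^2$, for every ergodic action and every $f\in L^2$.

\medskip
{\bf (A)} We start with the uniform estimate.

\pf{Proof of Theorem 2} Put $\err(t)=C(t)-\prod_i\int f_i\in[-1,1]$. Let $0<\eta<1$ and $q=\lceil1000k/\eta\rceil$, and assume that $\rho(\nu)<\eta q^{-L}$. We claim that $\nu(\{\err>\eta\})<\eta$.

If not, let $\nu_+$ be $\nu$ conditioned on this set. Then $\nu_+\leq\nu/\eta$, so $\rho(\nu_+)<q^{-L}$. The mean of $\err$ with respect to the product measure $\omega_n^{\otimes k}$ is $\int\prod_i\omega_n\cdot f_i-\prod_i\int f_i$, which is at most $\eta/4$ for large $n$. Since $\err\geq-1$, the set $\{\err\leq\eta/2\}$ then has measure at least $\eta/8$. Let $\nu_-$ be $\omega_n^{\otimes k}$ conditioned on that set. For large $n$,
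\[
\rho(\nu_-)\leq8\Vert\lambda(\omega_n)\Vert^2/\eta<q^{-L}.
\]
Perturb $\nu_+,\nu_-$, keeping their supports and these inequalities, so that their weights are rational with a common denominator. Use them as the distributions of the positive and the negative labels of a task with parameter $q$. This task is ripe in $\Gamma$, hence solved. By 1.1, $\eta/2\leq240/q$, a contradiction.

Exchanging the signs gives $\nu(\{\err<-\eta\})<\eta$ in the same way. So $\sum_t\nu(t)|\err(t)|\leq3\eta$. Now $\eta q^{-L}\geq(\eta/2000k)^{L+1}$, so we may take $\eta=4000k\rho(\nu)^{1/(L+1)}$ whenever this is less than 1. Otherwise the required bound is trivial. Thus $A=12000$ and $c=1/(L+1)$ work.\eop

{\bf (B)} To apply Theorem 2, we must show that every divergent sequence carries measures with small $\rho$. This is the purpose of 1.2 (ii).

\stm{Lemma 2.1} {\it Every ergodic action of $\Gamma$ is 2-mixing.}

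\pf{Proof} Let $\pi$ be the representation on the real $L^2$ functions of mean 0. If the lemma fails, there are distinct $\gamma_n$ such that $\pi(\gamma_n)$ converges weakly to some $T\neq0$. Then $TT^*T\neq0$. So there are $f_1,f_2:X\to[0,1]$ such that the vectors $\xi_i=f_i-\int f_i$ satisfy
\[
\langle TT^*T\xi_2,\xi_1\rangle=4\epsilon>0
\]
(replace $f_1$ by $1-f_1$ if necessary). Fix $q\geq200$ with $240/q<2\epsilon$, and an even $D\geq4q^{2L}$.

For $e\leq D/2$ choose distinct terms $a_e$ of the sequence $(\gamma_n)$ with $\langle\pi(a_e)T^*T\xi_2,\xi_1\rangle>3\epsilon$, and then distinct terms $b_e$ with
\[
\langle\pi(a_e)T^*\pi(b_e)\xi_2,\xi_1\rangle>3\epsilon .
\]
For any vector $\zeta$, the set of $a$ with $\langle\pi(a)\zeta,\xi_1\rangle<\epsilon$ is infinite. Indeed, if $\Vert\pi(\omega_m)\zeta\Vert<\epsilon$, it meets every left translate of the support of $\omega_m$. So for $e>D/2$ we can choose new distinct $b_e$, and then new distinct $a_e$, with
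\[
\langle\pi(a_e)T^*\pi(b_e)\xi_2,\xi_1\rangle<\epsilon .
\]
This defines a pattern $\tau$ which is faithful in $\Gamma$. For large $n$ these inequalities remain true with $\pi(\gamma_n^{-1})$ in place of $T^*$, and $\tau(\gamma_n^{-1})$ is solved. Since $C(1,\gamma)=\int f_1\int f_2+\langle\pi(\gamma)\xi_2,\xi_1\rangle$, this contradicts 1.1.\eop

\stm{Lemma 2.2} {\it Every divergent sequence $(t^n)$ in $\Gamma^k$ carries finitely supported probability measures $\nu$ with $\rho(\nu)$ arbitrarily small.}

\pf{Proof} If all ergodic actions of a group are mixing, then the coefficients of every unitary representation without non-0 invariant vectors vanish at infinity \cite[Proposition 1.1]{CCLTV}. Since $\Gamma$ is not amenable, no representation of the reduced $C^*$-algebra $C_r^*(\Gamma)$ has a non-0 $\Gamma$-invariant vector. Every bounded functional on $C^*_r(\Gamma)$ is a linear combination of states. So, by 2.1 and the GNS construction, $\lambda(\gamma)\to0$ in the weak topology of the Banach space $C_r^*(\Gamma)$ as $\gamma\to\infty$.

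It follows that the sequence $\big(\lambda((t^n_i)^{-1}t^n_j)\big)_{i\neq j}$ is weakly null in the direct sum of $k(k-1)$ copies of $C_r^*(\Gamma)$. By Mazur's theorem it has convex combinations of arbitrarily small norm.\eop

{\bf Proof of Theorem 1}. By multilinearity it is enough to consider functions with values in $[0,1]$. If an ergodic action is not $k$-mixing, there are such functions, a divergent sequence $(t^n)$, and $\epsilon>0$ with $|\err(t^n)|\geq\epsilon$ for all $n$. The measures given by 2.2 then violate Theorem 2.\eop

{\bf (C)} We turn to the consequences.

\pf{Proof of Theorem 3} We can assume that $M$ is countable. The group $\Gamma$ has no proper subgroup of finite index, as the action on its cosets would be ergodic and not mixing. So all non-0 elements of $M$ have infinite orbits, and the action on the compact dual group $\widehat M$, with Haar measure, is ergodic.

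Suppose there is an infinite sequence of distinct solutions with no vanishing subsum. Put $\gamma_0=1$ and replace $m_0$ by $-m_0$, so that $\sum_{i=0}^k\gamma_im_i=0$. After passing to a subsequence, each $\gamma_i^{-1}\gamma_j$ is either constant or tends to infinity. This partitions $\{0,\dots,k\}$ into $r\geq2$ blocks. Summing within the blocks gives
\[
h_1m_1'+\dots+h_rm_r'=0,
\]
where the $m_j'$ are fixed and $(h_1,\dots,h_r)$ runs through a divergent sequence. We have $m_j'\neq0$ if the $j$th block does not contain the index 0. View the $m_j'$ as characters of $\widehat M$. Their correlation function equals 1 along the sequence, while the product of their integrals is 0. This contradicts $r$-mixing.\eop

We also record what happens to Epstein's co-inducing construction, in the notation of \cite[Section 3]{IKT}.

\stm{Corollary 2.3} {\it Let $F$ be the equivalence relation induced by an ergodic action of $\Gamma$, and let $E\subseteq F$ be induced by a free action of a countable group $\Delta$. Assume that there is no $E$-invariant set $B$ of positive measure with $[F|B:E|B]<\infty$. Then the action of $\Gamma$ co-induced from any measure preserving action of $\Delta$ is mixing of all orders.}

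\pf{Proof} By \cite[2.3]{IKT}, the function $\varphi_E(\gamma)=\mu(\{x:\gamma\cdot x\,E\,x\})$ is a coefficient of a representation without non-0 invariant vectors. So it vanishes at infinity, as in the proof of 2.2. By \cite[3.3]{IKT} the co-induced action is then ergodic, and Theorem 1 applies.\eop

\section{Random sparse lifts}

{\bf (A)} Call a group {\it admissible} if it is hyperbolic, has no element of order 2, and each non-trivial element of finite order has finite centralizer. In a hyperbolic group, the stabilizer $E(w)$ of the pair of boundary fixed points of an element $w$ of infinite order is virtually cyclic. In an admissible group it is infinite cyclic, since it has no involutions and no non-trivial finite normal subgroup.

A family $(H_\alpha)$ of subgroups is {\it malnormal} if $H_\alpha\cap xH_\beta x^{-1}\neq\{1\}$ implies $\alpha=\beta$ and $x\in H_\alpha$. For example, pairwise non-conjugate subgroups of the form $E(w)$ in an admissible group form a malnormal family.

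Let $\Theta$ be a $k$-diagram over a hyperbolic group $G$. The {\it degree} of a vertex is the number of cells containing it. If $\Delta$ is the maximal degree, put
\[
\dens(\Theta)=|\e|/|V|,\qquad\irr(\Theta)=\Delta/\dens(\Theta).
\]
Let $|\Theta|$ be the bipartite graph on $\e\sqcup V$ with an edge labelled $t_i(e)$ from $e$ to $v_i(e)$, for all $e,i$. The {\it holonomy} $\hol(p)\in G$ of an edge path $p$ is the product of its labels, inverted on edges traversed backwards. Thus $\Theta$ closes up iff all closed paths have trivial holonomy.

A {\it walk} of length $m$ is a path $v^0,e^1,v^1,\dots,e^m,v^m$ in $|\Theta|$ with $v^{j-1}\neq v^j$ for all $j$. It is {\it reduced} if consecutive cells are distinct, and {\it simple} if all its cells are distinct. For $\sigma\geq1$, we call $\Theta$ {\it $\sigma$-thin} if the number of walks of length $m$ with holonomy $g$ is $O(\sigma^m)$, uniformly in $g\in G$.

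Choose a base vertex in each component of $|\Theta|$. On the universal cover $T$ of a component, holonomy defines a {\it developing map} $\phi:T\to G$, which is equivariant with respect to the holonomy homomorphism on the fundamental group. We call $\Theta$ {\it quasiconvex} if all these maps are quasi-isometric embeddings. Equivalently, the fundamental group of each component maps injectively onto a quasiconvex subgroup of $G$. These free subgroups, for the components which are not trees, are the {\it groups of} $\Theta$.

\stm{Lemma 3.1} {\it (i) If the task $(\Theta,q)$ is ripe in $G$, then $\Theta$ is $\sigma$-thin for $\sigma=k^2q^{-L}\dens(\Theta)$, and $\irr(\Theta)=k$.

(ii) A quasiconvex $k$-diagram of maximal degree $\Delta$ is $3k\sqrt\Delta$-thin.}

\pf{Proof} (i) Here $\dens(\Theta)=|\e|/k$ and every degree is $|\e|$. Fix the sequence of vertices of a walk, in one of at most $k^{m+1}$ ways. The number of choices of cells giving holonomy $g$ is a matrix entry of a product of $m$ operators of the form $\sum_e\lambda(t_i(e)^{-1}t_j(e))$, $i\neq j$. Each has norm between 1 and $q^{-L}|\e|$. This gives the bound, and also $\sigma\geq1$.

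(ii) The fibers of $\phi$ have bounded size. So it is enough to bound the number of walks of length $m$ between two given vertices of $T$. This number is at most $\Vert W\Vert^m$, where $W$ is the adjacency operator of the relation of being distinct vertices of a common cell. Root $T$ at a vertex. The neighbors of a vertex in this relation are its grandparent, at most $k-2$ siblings, and at most $k\Delta$ grandchildren. Accordingly $W=P+S+P^*$ with $\Vert P\Vert\leq\sqrt{k\Delta}$ and $\Vert S\Vert\leq k$. So $\Vert W\Vert\leq3k\sqrt\Delta$.\eop

{\bf (B)} Let $q\geq100k$ and $u\geq q^6$ be integers. Say that a $k$-diagram $\Theta$ is {\it $(q,u)$-rich} if $\irr(\Theta)\leq q^5$ and $\Theta$ is $\sigma$-thin for some $\sigma\leq u^{-2001}\dens(\Theta)$.

\stm{Proposition 3.2} {\it Let $G$ be admissible and let $\calz$ be a finite malnormal family of infinite cyclic subgroups. Consider finitely many diagrams $\Theta$ over $G$, each of them $(q,u)$-rich, where $k,q,u$ may depend on $\Theta$. Then they have lifts $\Theta'$, with the girths of the graphs $|\Theta'|$ as large as we wish, such that:

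(i) $\dens(\Theta')\geq u/2$, $\irr(\Theta')\leq q^2\irr(\Theta)$ and $\disc(\Theta')\leq\disc(\Theta)+20/q$.

(ii) $\Theta'$ is quasiconvex and the map $|\Theta'|\to|\Theta|$ is locally injective.

(iii) The groups of all the $\Theta'$, together with $\calz$, form a malnormal family.

(iv) If two distinct non-backtracking paths in $|\Theta'|$ have the same image in $|\Theta|$, their length is less than $1/6$ of the girth of $|\Theta'|$.}

\pf{Proof} Fix a word metric on $G$. Let $N$ be a large integer, the same for all the diagrams. All implied constants are independent of $N$. For each $\Theta$ put
\[
n=u|V|N,\quad\theta=\frac n{|\e|N}=\frac u{\dens(\Theta)},\quad b=\irr(\Theta),\quad d=u^2,\quad\ell=\Big\lfloor\frac{\log N}{200\log d}\Big\rfloor .
\]
If $\Delta$ is the maximal degree of $\Theta$, the hypotheses give
\[
\theta\Delta=bu,\qquad k\theta\Delta\leq d,\qquad\theta\leq\theta\sigma\leq d^{-1000}.
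\]
Form a random lift with vertex set $V\times\{1,\dots,N\}$ and $n$ independent cells. To sample a cell, choose $e\in\e$ and $x_1,\dots,x_k\in\{1,\dots,N\}$ uniformly and independently. The new cell lies over $e$ and has the vertices $(v_i(e),x_i)$. Different diagrams are sampled independently.

Fix a walk of length $m\geq1$ in $\Theta$. To lift it to a simple walk we must choose $m$ distinct cells, which must lie over the right cells and agree at $m-1$ vertices. A walk enters and leaves a cell through different coordinates, so these conditions are independent. The expected number of simple lifts is therefore at most $n^m|\e|^{-m}N^{1-m}=N\theta^m$. For closed lifts there is an additional factor $1/N$. For pairs of simple walks with no common cell, the bounds multiply. Since $\Theta$ has at most $|V|(k\Delta)^m$ walks of length $m$, the expected number of simple walks of length $m$ is
\begin{equation}
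O(Nd^m),
\end{equation}
and the expected number of those with holonomy in a given finite set $Y$ is
\begin{equation}
O(N|Y|d^{-1000m}).
\end{equation}

{\it Step 1: deletions.} Fix $\kappa>0$ such that the ball of radius $\kappa m$ in $G$ has $O(2^m)$ elements. Delete every cell which

(a) shares a vertex with another cell lying over the same cell of $\Theta$; or

(b) has a vertex belonging to more than $qkbu$ other cells; or

(c) lies on a cycle with at most $100\ell$ cells; or

(d) is the first cell of a simple walk of some length $m\geq m_0$ whose holonomy has length $<\kappa m$.

A cell satisfies (a) with probability at most $k\theta\leq1/q$. It satisfies (b) with probability at most $1/q$, by Markov's inequality. The expected number of cells in (c) is $O(\ell d^{100\ell})=o(N)$. By (2), the expected number in (d) is at most $n/q$, for a suitable $m_0$ independent of $N$. So, for large $N$, with probability at least $1/2$ we delete at most $8n/q$ cells. By independence, this happens for all the diagrams at once with probability bounded away from 0. Let $\Theta'$ consist of all the vertices and the remaining cells.

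For a fixed $\{0,1\}$-valued function $F$ on the new vertices, the expectation of $s(e)\prod_iF(v_i(e))$ for a random cell has absolute value at most $\disc(\Theta)$; to see this, average $F$ over the fibers. By Hoeffding's inequality, the mean over the $n$ cells differs from this expectation by more than $1/q$ with probability at most $2\exp(-n/2q^2)$. There are $2^{|V|N}$ such $F$, and $n\geq q^6|V|N$. So with probability tending to 1 the sample has discrepancy at most $\disc(\Theta)+1/q$. The deletions change it by at most $16/q$. Also $\dens(\Theta')\geq u/2$, and the degrees in $\Theta'$ are at most $2qkbu\leq q^2b\dens(\Theta')$. This gives (i).

Local injectivity follows from (a). By (c), the girth of $|\Theta'|$ exceeds $200\ell$, and reduced walks of length at most $100\ell$ are simple. By (d), these walks develop to quasigeodesics with constants independent of $N$. By the local-to-global principle for quasigeodesics \cite[Chapter 3]{CDP}, for large $N$ all reduced walks develop to quasigeodesics, again with constants independent of $N$. This gives (ii).

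\medskip
{\it Step 2: no long coincidences.} A {\it line} is a bi-infinite reduced walk $P=(P_s)_{s\in\bbZ}$, listed by its vertices, in the universal cover of a component of some $|\Theta'|$. By stability of quasigeodesics there is $K$, independent of $N$, with the following property. If two sets, each a translate of a developed line or of a member of $\calz$, have the same pair of endpoints in $\partial G$, then their Hausdorff distance is at most $K$. Let $B$ be the ball of radius $K$ in $G$. With probability tending to 1, the samples satisfy the following two conditions.

\medskip
$(*)$ Let $p,p'$ be simple walks in samples with parameters $\ell,\ell'$, where $p$ has length at least $\ell$ and $p'$ has length between 1 and $100\ell'$. If $\hol(p)\in B\hol(p')B$, then $p,p'$ have a common cell.

\medskip
$(**)$ No simple walk of length $\ell$ has holonomy in $BZB$ with $Z\in\calz$.

\medskip
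Indeed, fix the image of $p'$ and count the possible images of $p$ by thinness. As in (1) and (2), the expected number of violations of $(*)$ is
\[
O\big(N(d')^{100\ell'}\cdot Nd^{-1000\ell}\big)=O(N^{2+1/2-5}).
\]
For $(**)$ use (2), noting that $BZB$ has $O(\ell)$ elements of length $O(\ell)$.

Fix from now on a large $N$ and an outcome with all the properties above.

\medskip
{\it Step 3: malnormality.} Let $H_\alpha$ run over the groups of the $\Theta'$, with corresponding trees $T_\alpha$ and parameters $\ell_\alpha$. Write $\dist$ for the distance between vertices of $T_\alpha$, counted in cells. A non-trivial element of $H_\alpha$ moves every vertex by more than $100\ell_\alpha$, and it has a line as its axis. If it were conjugate into some $Z\in\calz$, its developed axis would be $K$-close to a coset of $Z$, contrary to $(**)$.

Let $J$ bound the length of the holonomy of walks of length 1. Choose $K'$, independent of $N$, such that two vertices of a line whose images are within $3K+J$ of each other have $\dist\leq K'$. We can assume that every $\ell_\alpha$ exceeds $K'$.

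\medskip
{\bf Claim}. {\it Let $P,Q$ be lines in $T_\alpha,T_\beta$, and let $x\in G$ be such that $\phi(P)$ and $x\phi(Q)$ have the same endpoints. If $\phi(P_s)$ and $x\phi(Q_j)$ are $K$-close, then $\alpha=\beta$ and $\dist(P_s,hQ_j)\leq3\ell_\alpha$ for some $h\in H_\alpha$.}

\medskip
Granting this, suppose that $1\neq w\in H_\alpha\cap xH_\beta x^{-1}$. Let $P,Q$ be the axes of $w$ and $x^{-1}wx$. For each $s$ choose $j(s)$ such that $\phi(P_s)$ and $x\phi(Q_{j(s)})$ are $K$-close. The claim gives $\alpha=\beta$, so we drop this index, and it gives $h_s\in H$ with $\dist(P_s,h_sQ_{j(s)})\leq3\ell$. Since $|j(s+1)-j(s)|\leq K'$, the element $h_s^{-1}h_{s+1}$ moves a vertex by at most $6\ell+1+K'$. So all the $h_s$ are equal to a single $h$. Then $P$ lies in a bounded neighborhood of $hQ$, and as these are lines in a tree, $P=hQ$ as sets.

Put $y=xh^{-1}$. We must show that $y=1$. Since $y\phi(P)=x\phi(Q)$, we have $y\in E(w)$. So if $y\neq1$, it has infinite order. For each $s$, the point $\phi(P_s)$ is $K$-close to $y\phi(P_i)$ for some $i$ with $|i-s|\leq3\ell$. For $r\geq0$ choose $i_r$ such that $\phi(P_0)$ is $K$-close to $y^r\phi(P_{i_r})$, with $i_0=0$. Then $|i_{r+1}-i_r|\leq3\ell+K'\leq4\ell$ and $|i_r|\to\infty$. So $3\ell<|i_r|\leq7\ell$ for some $r$. The claim, applied to $P,P,y^r$, gives $h'\in H$ with $\dist(P_0,h'P_{i_r})\leq3\ell$. Then $h'\neq1$, but $h'$ moves $P_{i_r}$ by at most $10\ell$. This contradiction proves (iii).

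\pf{Proof of the claim} For $i\geq s$ choose $j(i)$ such that $\phi(P_i)$ and $x\phi(Q_{j(i)})$ are $K$-close, with $j(s)=j$. Consecutive values differ by at most $K'$. Stop at the first $i$ for which $i-s=\ell_\alpha$ or $|j(i)-j|\geq\ell_\beta$. Consider the segments from $P_s$ to $P_i$ and from $Q_j$ to $Q_{j(i)}$. Their lengths are at most $\ell_\alpha$ and $2\ell_\beta$. Both are non-trivial, since $j(i)=j$ would give $\ell_\alpha=i-s\leq K'$. They project to simple walks whose holonomies agree up to multiplication by $B$ on both sides, and one of them has length at least its own parameter $\ell$. By $(*)$ the projections have a common cell, which proves the claim.

\medskip
{\it Step 4: small cancellation.} Suppose that two distinct non-backtracking paths in $|\Theta'|$ with the same image have more than $24\ell$ edges. By local injectivity they differ at every position. Trimming them, we get reduced walks $p,p'$ of length $12\ell$ with the same image. Their union contains no cycle. By $(*)$, their initial subwalks of length $\ell$ have a common cell, and so do their final subwalks of length $\ell$. Between these two cells $p$ and $p'$ coincide, with a shift of position $r$, where $0<|r|<\ell$. So the image of $p$ has period $|r|$ between positions $2\ell$ and $10\ell$. Hence $p$ contains two subwalks of length $\ell$ with the same image and no common cell, contrary to $(*)$. As the girth exceeds $200\ell$, this proves (iv).\eop

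{\bf (C)} We use the graphical small cancellation theorem of Gromov, in the form proved by Ollivier \cite[Theorem 1]{OL}. Let a finite graph be labelled by free generators so that non-backtracking paths read reduced words. Assume that every word read along two distinct non-backtracking paths has length less than $1/6$ of the girth. Then the quotient of the free group by the words read along closed paths is torsion-free and hyperbolic, and no non-trivial reduced word shorter than the girth is trivial in it.

\stm{Corollary 3.3} {\it Let $\Theta$ be a quasiconvex, $(q,u)$-rich diagram over an admissible group $G$, with groups $H_1,\dots,H_r$, and let $Y\subseteq G\setminus\{1\}$ be finite. Then there are normal subgroups $N_j\trianglelefteq H_j$, disjoint from $Y$, such that each $H_j/N_j$ is torsion-free hyperbolic, and some lift of $\Theta$ of discrepancy at most $\disc(\Theta)+20/q$ closes up in $G/\langle\!\langle N_1,\dots,N_r\rangle\!\rangle$.}

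\pf{Proof} Take $\Theta'$ from 3.2. Identify $H_j$ with the fundamental group of its component of $|\Theta|$. Let $N_j$ be normally generated by the conjugacy classes of the images of the closed paths of $|\Theta'|$ over that component. Then $\Theta'$ closes up in the quotient.

Label each edge of $|\Theta'|$ by its image in $|\Theta|$. By 3.2 (ii), (iv) the theorem above applies. The free group on the edges of $|\Theta|$ is the fundamental group of the graph obtained by identifying all points of $\e\sqcup V$. So it is the free product of the $H_j$ and a free group, and its quotient in the theorem is the free product of the $H_j/N_j$ and a free group. Thus each $H_j/N_j$ is torsion-free and hyperbolic. Finally, $N_j$ misses $Y$ once the girth is large.\eop

\section{Dehn fillings and elements of finite order}

{\bf (A)} Throughout this section $G$ is admissible and $\calp$ is a finite malnormal family of infinite, torsion-free quasiconvex subgroups. Then $G$ is hyperbolic relative to $\calp$ \cite[Theorem 7.11]{B}. A {\it filling} of $(G,\calp)$ is the quotient $\bar G$ of $G$ by the normal closure of subgroups $N_P\trianglelefteq P$, $P\in\calp$. A statement holds for {\it all sufficiently long fillings} if it holds whenever the $N_P$ avoid a certain finite subset of $G\setminus\{1\}$.

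Fix a finite generating set of $G$ containing generators of each $P$, and denote word length by $|\cdot|$. Let $\bar P$ be the image of $P$ in $\bar G$. The {\it cusped space} $\bar\calx$ is the Cayley graph of $\bar G$ with a {\it horoball} attached to each left coset of each $\bar P$. The horoball has vertices $(h,s)$, where $h$ is in the coset, $s=0,1,2,\dots$ is the {\it depth}, and $(h,0)=h$. We join $(h,s)$ to $(h,s+1)$, and to $(h',s)$ when $h^{-1}h'\neq1$ has length at most $2^s$ in the generators of $\bar P$. Write $d$ for the graph metric. The group $\bar G$ acts on $\bar\calx$ by isometries which preserve depth.

We need the following theorems. They are stated, with torsion allowed, in \cite[Section 2]{GMS}.

\medskip
(F1) (Osin \cite{OS1}, Groves-Manning \cite{GM}.) Given a finite subset of $G$, for all sufficiently long fillings the map $G\to\bar G$ is injective on that set, $\bar P=P/N_P$, and $\bar G$ is hyperbolic relative to the groups $\bar P$. If these are hyperbolic, then so is $\bar G$, and they are quasiconvex and almost malnormal (the intersections in the definition of malnormality are finite).

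\medskip
(F2) (Agol-Groves-Manning \cite[Proposition 2.3]{AGM}.) There is $\delta$ such that $\bar\calx$ is $\delta$-hyperbolic for all sufficiently long fillings.

\medskip
We take $\delta$ so that triangles are $\delta$-thin and the Gromov products satisfy $(x|z)\geq\min\{(x|y),(y|z)\}-\delta$. Two standard facts about such graphs will be used. If an isometry moves both ends of a geodesic by at most $M$, then it moves every point of it by at most some integer $M'=M'(M,\delta)$. Every finite group of isometries has a vertex orbit whose diameter is bounded in terms of $\delta$ alone.

Finally, the definition of the edges gives the following.

\medskip
(F3) If $d((h,s),(h',s'))\leq M$, then $|h^{-1}h'|\leq M2^{s+M}$. If also $s>M$, then the two vertices lie in the same horoball, and $h^{-1}h'$ is a word of at most that length in the generators of the corresponding $\bar P$.

\medskip
{\bf (B)} The next lemma supplies the uniformity on which the construction rests.

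\stm{Lemma 4.1} {\it Let $f\in G\setminus\{1\}$ have finite order and let $M\geq0$. There is $R$ such that, for all sufficiently long fillings, every vertex $x$ of $\bar\calx$ with $d(x,fx)\leq M$ satisfies $d(1,x)<R$.}

\pf{Proof} We can assume that $M\geq|f|$. Put $M'=M'(M,\delta)$ and $M''=M'2^{2M'+1}$. The set $Y=\{h\in G:|h^{-1}fh|\leq M''\}$ is finite, since $f$ has finite centralizer. Fix an integer $R>M'+\max_{h\in Y}|h|$. Consider a filling which satisfies (F2) and is injective on the ball of radius $2R2^R+|f|+M''$.

Suppose that $d(x,fx)\leq M$ and $d(1,x)\geq R$. Consider the initial segment of length $R$ of a geodesic from 1 to $x$. Each of its vertices is moved by at most $M'$ under $f$. Each has the form $(\bar h,s)$, where $\bar h$ is the image of some $h\in G$ with $|h|\leq R2^R$.

If one of them has depth $M'+1$, then (F3) and injectivity give $h^{-1}fh\in P$ for some $P\in\calp$. This is impossible, as $P$ is torsion-free. So all the depths are at most $M'$. For the last vertex, (F3) and injectivity now give $h\in Y$. Thus $R\leq|h|+M'<R$, a contradiction.\eop

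\stm{Lemma 4.2} {\it For all sufficiently long fillings in which each $\bar P$ is either torsion-free hyperbolic or finite of odd order, the group $\bar G$ is admissible.}

\pf{Proof} It is hyperbolic by (F1). Choose $M\geq M'(1,\delta)$, depending only on $\delta$, so that every finite group of isometries of $\bar\calx$ has a vertex orbit of diameter $\leq M$. Put $M_1=M2^{2M}$. Let $\Phi$ be the set of non-trivial elements of $G$ of finite order and length $\leq M_1$. Take the filling to be injective on the ball of radius $2M_1$, and so long that 4.1 holds for every $f\in\Phi$ with the constant $M_1$. Let $\bar f\in\bar G\setminus\{1\}$ have finite order.

Suppose first that $\langle\bar f\rangle$ has a vertex orbit of diameter $\leq M$ and depth $\leq M$. By (F3), after conjugation $\langle\bar f\rangle$ lies in the ball of radius $M_1$. By injectivity, the short preimages of its elements form a subgroup of $G$ isomorphic to it. So $\bar f$ has odd order and is the image of an element of $\Phi$. If $z$ commutes with $\bar f$, then $d(z,\bar fz)=d(1,\bar f)\leq M_1$. By 4.1 and (F3), the centralizer is finite.

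Otherwise there is such an orbit at depth $>M$. By (F3), after conjugation $\bar f$ lies in some $\bar P$, which must then be finite of odd order. Let $x$ be a vertex in the horoball over $\bar P$, so deep that all elements of $\bar P$ move it by at most 1. If some $z\notin\bar P$ commuted with $\bar f$, all powers of $\bar f$ would move both $x$ and $zx$ by at most 1. A geodesic from $x$ to $zx$ contains a vertex of depth 0, and we would be in the first case. So the centralizer lies in $\bar P$.\eop

{\bf (C)} Call a pattern {\it active} in $G$ if all the elements $a_e^{-1}a_{e'}$ and $b_eb_{e'}^{-1}$, for $e\neq e'$, are non-trivial and of finite order in $G$. The norm estimate in the next proof is the usual ping-pong estimate, which goes back to Powers \cite{P}. What matters is that the exceptional set is known before the filling is chosen.

\stm{Lemma 4.3} {\it Let $\tau$ be active in $G$. There is a finite set $Y\subseteq G$ such that, for all sufficiently long fillings and all $g\in\bar G$ outside the image of $Y$, the task $\tau(g)$ is ripe in $\bar G$.}

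\pf{Proof} Let $\Phi$ be the set of elements in the definition of an active pattern, and let $M$ bound their lengths. Take an integer $R\geq M$ as in 4.1 for all $f\in\Phi$, with the constant $M+2\delta$. Gromov products will be taken in $\bar\calx$, based at 1. We first check that
\begin{equation}
(g|fg)<R\qquad\text{for all }g\in\bar G,\ f\in\Phi .
\end{equation}
Otherwise let $y,y'$ be the points at distance $R$ from 1 on geodesics $[1,g]$ and $[1,fg]$. Then $d(y,y')\leq\delta$. Thinness of the triangle with vertices $1,f,fg$ gives $d(y',fy)\leq M+\delta$. This contradicts the choice of $R$.

Let $r=d(1,g)>2(R+M+\delta)$. By (F3), this excludes only the image of a fixed finite set $Y\subseteq G$. Put
\[
U=\{x\in\bar G:(x|g)\geq r/2\},\qquad U'=\{x\in\bar G:(x|g^{-1})>r/2\}.
\]
Since $(gx|g)+(x|g^{-1})=r$, we have $gx\in U\Leftrightarrow x\notin U'$. If $x\in U\cap fU$ with $f\in\Phi$, then $(x|fg)\geq r/2-M$, so $(g|fg)\geq r/2-M-\delta>R$, contrary to (3). In the same way $U'\cap fU'=\emptyset$. So the sets $a_eU$ are pairwise disjoint, and so are the sets $b_e^{-1}U'$.

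Let $P_e,Q_e$ be the projections of $\ell^2(\bar G)$ onto $\ell^2(a_eU)$ and $\ell^2(b_e^{-1}U')$. Then
\[
\sum_{e=1}^D\lambda(a_egb_e)=\sum_{e=1}^DP_e\lambda(a_egb_e)+\sum_{e=1}^D\lambda(a_egb_e)Q_e .
\]
By orthogonality, each sum on the right has norm at most $\sqrt D$. As $2/\sqrt D\leq q^{-L}$, the task is ripe.\eop

\section{Construction of the group}

{\bf (A)} Solving one task adds relations, and these may destroy the ripeness of other tasks $\tau(g)$. We deal with this by lifting each task three times. The first lift gives malnormal subgroups which will contain the new relators. By 4.3, these subgroups already determine a finite set of endangered tasks. The second lift is chosen jointly with first lifts of the endangered tasks, which are thereby protected. The third lift gives the relators.

For a task with parameter $q$ put
\[
u_3=q^6,\qquad u_2=u_3^{5000},\qquad u_1=u_2^{5000},
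\]
so that $q^L=u_1^{2002}$. By 3.1 (i), the diagram of a ripe task is $(q,u_1)$-rich. By 3.1 (ii), a quasiconvex $k$-diagram with $\irr\leq q^5$ and $\dens\geq u^{5000}/2$, where $u\geq q^6$, is $(q,u)$-rich, because
\[
\sigma/\dens=3k\sqrt{\irr/\dens}\leq5kq^{5/2}u^{-2500}\leq u^{-2001}.
\]
Thus 3.2 can be applied three times in succession, with $u=u_1,u_2,u_3$. The first two lifts have $\irr\leq q^3$ and $\irr\leq q^5$, and the three lifts have discrepancy at most $20/q$, $40/q$ and $60/q$.

A {\it preparation} of a task in a hyperbolic quotient $G$ of $G_0$ is a lift $\Theta^1$ which is quasiconvex over $G$ and satisfies $\dens\geq u_1/2$, $\irr\leq q^3$ and $\disc\leq20/q$.

\medskip
{\bf (B)} We can now give the remaining proof.

\pf{Proof of Theorem 1.2} Enumerate the tasks, the patterns and the elements of $G_0$. We construct epimorphisms
\[
G_0\to G_1\to G_2\to\cdots
\]
of infinite admissible groups. Each $G_n$ comes with a finite list of {\it pending} tasks, and with a preparation of each of them in $G_n$, such that the groups of all these preparations form a malnormal family. For $n=0$ the list is empty. Suppose that $G_n$ and its list have been constructed.

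Let $w$ be the first element of $G_0$ which has infinite order in $G_n$, and put $Z=E(w)\leq G_n$. Since $G_n$ is infinite and has property (T), it is non-elementary. So it has a subgroup $Z'=E(w')$ which is not conjugate to $Z$. Let $\calp$ consist of the groups of the preparations, together with $Z$ unless $Z$ is conjugate into one of them. A cyclic group which meets a malnormal subgroup non-trivially is contained in it, so $\calp$ is malnormal.

Apply 4.3 to $(G_n,\calp)$ and to each of the first $n$ patterns which is active in $G_n$. Let $Y_n\subseteq G_n$ be the union of the resulting finite sets. Consider the first $n$ tasks, together with the tasks $\tau(y)$, where $\tau$ is one of the first $n$ patterns and $y\in Y_n$. Call {\it new} those among them which are ripe in $G_n$.

Apply 3.2, with $\calz=\{Z,Z'\}$, simultaneously to the preparations of the pending tasks, with $u=u_2$, and to the diagrams of the new tasks, with $u=u_1$. We obtain a second lift $\Theta^2$ of each pending task and a preparation of each new task. Their groups, together with $Z$ and $Z'$, form a malnormal family $\calq$ of torsion-free quasiconvex subgroups. Let $G_{n+1}$ be the filling of $(G_n,\calq)$ with the following kernels:

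(a) in the groups of each $\Theta^2$, the kernels given by 3.3 with $u=u_3$;

(b) in $Z$, a subgroup of large odd index;

(c) in $Z'$ and in the groups of the new preparations, the trivial subgroup.

\noindent These fillings can be taken as long as we wish. By 4.2 and (F1), we can therefore arrange that $G_{n+1}$ is admissible, and that the groups in (c) embed in it as an almost malnormal family of quasiconvex subgroups. They are torsion-free, so the family is malnormal. In particular $G_{n+1}$ is infinite, and the new preparations are preparations in $G_{n+1}$. The new tasks become its pending tasks. The tasks that were pending in $G_n$ are solved in $G_{n+1}$, and $w$ has finite order there.

Each non-trivial kernel in (a) and (b) is conjugate into a member of $\calp$. Hence $G_{n+1}$ is also a filling of $(G_n,\calp)$, with kernels $P\cap\ker(G_n\to G_{n+1})$. By (F1) for $\calq$, we can make $G_n\to G_{n+1}$ injective on any prescribed finite set. So we can also require this filling of $(G_n,\calp)$ to be long enough for 4.3. This gives:

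\medskip
$(\dagger)$ If $\tau$ is one of the first $n$ patterns and is active in $G_n$, then $\tau(g)$ is ripe in $G_{n+1}$ for every $g\in G_{n+1}$ outside the image of $Y_n$.

\medskip
This completes the inductive step. Let $\Gamma$ be the direct limit of the $G_n$. It is a torsion group. It is infinite, since otherwise it would be finitely presented and so equal to some $G_n$. Every task which is new at some stage is solved in $\Gamma$. In particular, a task which is ripe in $G_n$ for all large $n$ is solved in $\Gamma$. A task which is ripe in $\Gamma$ is ripe in every $G_n$, so (i) follows.

For (ii), let $\tau$ be faithful in $\Gamma$. As $\Gamma$ is a torsion group, there is $n_0$ such that $\tau$ is among the first $n_0$ patterns and is active in $G_n$ for all $n\geq n_0$. Call an element $g$ of any $G_n$ {\it settled} if $\tau(g)$ is solved in $\Gamma$, or if the image of $g$ in $\Gamma$ lies in the image of $Y_{n_0}$. This depends only on the image of $g$ in $\Gamma$.

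We claim that, for $n>n_0$ and $g\in G_n$, either $g$ is settled or $\tau(g)$ is ripe in $G_n$. For $n=n_0+1$ this is $(\dagger)$. Assume it for $n$, and let $g\in G_{n+1}$ be such that $\tau(g)$ is not ripe in $G_{n+1}$. By $(\dagger)$, $g$ is the image of some $y\in Y_n$. Either $y$ is settled, or $\tau(y)$ is ripe in $G_n$. In the second case $\tau(y)$ is new at stage $n$, so it is solved in $\Gamma$. In both cases $g$ is settled, which proves the claim.

If some $g\in G_0$ were not settled, then $\tau(g)$ would be ripe in $G_n$ for all $n>n_0$, hence solved in $\Gamma$, a contradiction. So $\tau(g)$ is solved for every $g\in\Gamma$ outside the finite image of $Y_{n_0}$.\eop

\end{document}
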